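\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Gal}{Gal}

\subjclass[2020]{11D88, 11D72, 11E76}
\keywords{Artin's conjecture, $p$-adic forms, Ax--Kochen theorem, Teichm\"uller representatives}
\title{A linear lower bound in the Ax--Kochen theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ax and Kochen proved that Artin's conjecture on $p$-adic forms of degree $d$ holds outside a finite set of primes. We show that this set is large for every large $d$, including prime $d$. It contains all primes up to $d/(13\log d)$, and at least half of the primes up to $d/63$ asymptotically. In particular, the threshold in the Ax--Kochen theorem grows at least linearly with $d$. We also show that over any finite extension of $\Q_p$ the conjecture holds in only finitely many degrees.
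\end{abstract}
\maketitle

\section{Introduction}

Artin conjectured \cite[Preface]{Ar} that a form of degree $d$ in more than $d^2$ variables over a $p$-adic field has a non-trivial zero. This is true for $d\leq 3$, but Terjanian \cite{Te} found a quartic counterexample over $\Q_2$, and Browkin \cite{Bk} found counterexamples over each $\Q_p$. Arkhipov--Karatsuba \cite{AK}, Lewis--Montgomery \cite{LM} and Brownawell \cite{Bw} later showed that no power of $d$ can replace $d^2$, and Alemu \cite{Al} extended this to finite extensions of $\Q_p$.

In the other direction, Ax and Kochen \cite{AxK} proved that the set
\[
\A(d)=\{p \mid \text{Artin's conjecture fails in degree $d$ over $\Q_p$}\}
\]
is finite for every $d$. The classical constructions say little about this set. They require $d$ to be even and divisible by $p-1$, so for a given $d$ they supply at most $d^{o(1)}$ primes. Heath-Brown asked whether there is any counterexample of odd degree \cite[Question 1]{HB}. The preprint \cite{P1} gives examples of odd degree divisible by $(p-1)/2$ when $p>3$ and $p\equiv 3 \bmod 4$, and \cite{P2} gives three cubic forms in $28$ variables with no common non-trivial zero over $\Q_2$. For a single form of prime degree, the published results that we know of are all positive; see \cite{Du,Wo} for $d=5,7,11$.

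This leaves the following problem.

\begin{q}\label{q}
For an arbitrary large degree $d$, how many primes does $\A(d)$ contain, and how large are they?
\end{q}

Our main result produces counterexamples with no arithmetic restriction on the degree, as soon as the degree is slightly larger than the prime.

\begin{thm}[=Theorem \ref{main}]\label{T1}
Let $p$ be an odd prime and let $K$ be a finite unramified extension of $\Q_p$ with residue field $\F_q$. Let $R\geq 3$ and $d$ be integers such that
\[
\gcd(R,q-1)\mid d \qquad\text{and}\qquad d>(12R+27)(q-1).
\]
Then there is a form of degree $d$ over $K$ in more than $d^2$ variables with no non-trivial zero.
\end{thm}

The first condition is empty if $R$ is prime to $q-1$, and there is always such an $R$ of size $O(\log q)$.

\begin{rem}
The forms are explicit. For instance, we obtain a counterexample of prime degree $59$ over $\Q_3$ (Remark \ref{59}). By compactness, a small perturbation of a form with no non-trivial zero still has none. The examples over $\Q_p$ may therefore be taken to be non-singular and to have integer coefficients.
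\end{rem}

For Question \ref{q} we obtain the following lower bounds.

\begin{thm}[=Corollary \ref{exc}]\label{T2}
For all large $d$, the set $\A(d)$ contains every prime $p\leq d/(13\log d)$. Moreover, as $d\to\infty$,
\[
|\A(d)|\geq \Big(\frac1{126}-o(1)\Big)\frac{d}{\log d}
\qquad\text{and}\qquad
\max\A(d)\geq \Big(\frac1{63}-o(1)\Big)d.
\]
\end{thm}

\begin{rem}
We do not determine the true size of $\A(d)$. Our method gives no prime larger than $d$, and we prove no upper bound.
\end{rem}

The proof of Theorem \ref{T1} does not apply to dyadic or ramified fields. We treat these by a second construction, based on a monodromy argument, which is not uniform in the field.

\begin{thm}[=Theorem \ref{all}]\label{T3}
For every finite extension $K$ of $\Q_p$ there is a $\delta>0$ such that, for all large $d$, some form of degree $d$ over $K$ in at least $d^{2+\delta}$ variables has no non-trivial zero.
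\end{thm}

We use several known ideas. Adding forms that take few values modulo $p^2$ is the mechanism of the examples of Terjanian and Browkin. Interpolating with respect to the degree goes back to Arkhipov and Karatsuba. Composition of forms is taken from Lang \cite{La}, and the use of products of forms to reach new degrees is taken from Ax \cite{Ax}.

The range in Theorem \ref{T1} comes from two further observations. First, one can alter the second $p$-adic digit of a norm form by \emph{adding} a multiple of $q-1$ to its degree, and the result depends linearly on the amount added. Second, one can evaluate this linear function at a generator of an unramified extension. The uncontrolled digits then enter in a triangular way, and they no longer matter.

Section \ref{s2} constructs the modified norm forms. Section \ref{s3} proves Theorem \ref{T1}, and Section \ref{s4} proves Theorem \ref{T3}. The bounds for $\A(d)$ are deduced in Section \ref{s5}.

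\medskip
\noindent{\bf Notation.}
Throughout, $K$ is a finite extension of $\Q_p$ with ring of integers $\O_K$, uniformizer $\pi$ and residue field $\F_q$. The valuation $v$ satisfies $v(\pi)=1$. All extensions of $K$ that we use are finite and unramified. For such an extension $E/K$ the trace $\O_E\to\O_K$ is surjective, and $\sigma$ denotes the automorphism lifting the $q$-th power map.

We write $[a]$ for the Teichm\"uller representative of an element $a$ of a residue field. For $x\in\O_E$ we put $\omega(x)=[x\bmod \pi]$, so $\omega(x)=0$ if $x$ is not a unit. We count $0$ as a Teichm\"uller representative.

A \emph{form on $E$ with values in $L$} is a homogeneous polynomial map of $K$-vector spaces $E\to L$. In integral bases it is a system of $[L:K]$ forms in $[E:K]$ variables over $K$. It is \emph{integral} if these have coefficients in $\O_K$, and \emph{anisotropic} if it has no non-trivial zero. A vector is \emph{primitive} if it is integral and non-zero modulo $\pi$.

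\section{Families of modified norm forms}\label{s2}

We will assemble forms by means of the following standard observation, valid for any $K$.

\begin{lem}\label{pack}
Let $F_1,\dots,F_s$ be forms of degree $d$ in disjoint sets of variables, with values in the same unramified extension of $K$. Suppose that $v(F_i(x))$ lies in a set $S_i\subset\Z$ for every primitive $x$, and that the $S_i$ are pairwise disjoint modulo $d$. Then $F_1+\dots+F_s$ is anisotropic.
\end{lem}

\begin{proof}
If $x_i\neq0$, then $v(F_i(x_i))\in S_i+d\Z$. At a non-zero point, some summand is therefore non-zero, and the non-zero summands have distinct valuations.
\end{proof}

The norm form $\nu_d$ of the unramified extension of degree $d$ takes unit values on primitive vectors. Hence
\begin{equation}\label{standard}
\nu_d(z_0)+\pi\nu_d(z_1)+\dots+\pi^{d-1}\nu_d(z_{d-1})
\end{equation}
is anisotropic in $d^2$ variables. This form uses one class of valuations modulo $d$ for every $d$ variables. We will fit more than $2d$ variables into two classes.

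For the rest of this section, $K$ is unramified over $\Q_p$ and $\pi=p$.

\begin{lem}\label{norm}
Let $m\geq2$ be prime to $p$, and let $E/K$ have degree $m$. There are integral forms $N_t\colon E\to K$ of degree $m+t(q-1)$, for $t=0,1,2,\dots$, with the following property. For every $x\in\O_E$ there is an $\eta(x)\in\O_K$ such that
\[
N_t(x)\equiv \omega(\Nm_{E/K}x)\,\big(1+p\,(t-m)\,\eta(x)\big) \bmod p^2\qquad\text{for all } t\geq0.
\]
\end{lem}

\begin{proof}
For $i\in\Z/m$ put $y_i=\sigma^i(x)$ and $u_i=y_{i-1}^q/y_i$. Let $N=\prod_i y_i$ be the norm, and define
\[
N_t=\frac1m\sum_{i\in\Z/m}N\,u_iu_{i-1}\cdots u_{i-t+1}.
\]
Multiplication by $u_i$ replaces a factor $y_i$ by $q$ factors $y_{i-1}$. By induction on $t$, each summand is thus a monomial of degree $m+t(q-1)$ in the $y_i$, with non-negative exponents. The sum is invariant under $\sigma$, so $N_t$ is an integral form with values in $K$.

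If $x$ is not a unit, both sides of the congruence vanish modulo $p^2$, since $m\geq2$. Suppose that $x$ is a unit. Then $y_{i-1}^q\equiv\omega(y_{i-1})^q=\omega(y_i)\bmod p^2$. Hence $u_i=1+p\delta_i$ with $\delta_i\in\O_E$, and $y_iu_i\equiv\omega(y_i)\bmod p^2$. Put $\eta=\frac1m\sum_i\delta_i\in\O_K$. Modulo $p^2$ we have
\[
\omega(N)\equiv N\prod_iu_i\equiv N(1+pm\eta),\qquad N_t\equiv N(1+pt\eta).
\]
These two congruences give the result.
\end{proof}

The next lemma is the only step in the proof of Theorem \ref{T1} with no analogue over a field of Laurent series over $\F_q$.

\begin{lem}\label{three}
There are $a_1,a_2,a_3\in\O_K$ such that
\[
a_1\omega_1+a_2\omega_2+a_3\omega_3\not\equiv0\bmod p^2
\]
whenever $\omega_1,\omega_2,\omega_3\in\O_K$ are Teichm\"uller representatives, not all zero.
\end{lem}

\begin{proof}
Let $\mathcal T\subset\O_K/p^2$ be the set of Teichm\"uller representatives. It contains $1$ but not $p$, so it is not closed under subtraction. Choose $\zeta,\zeta'\in\mathcal T$ with $a=\zeta-\zeta'\notin\mathcal T$, and consider
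\[
\mathcal T^2\to\O_K/p^2,\qquad(\omega_1,\omega_2)\mapsto\omega_1-a\omega_2 .
\]
This map vanishes only at $(0,0)$, because $a\notin\mathcal T$. It takes the same value at $(\zeta,1)$ and $(\zeta',0)$. Both sets have $q^2$ elements, so some $b$ is not in the image. The image is stable under multiplication by $\mathcal T\setminus\{0\}$, so it contains no $b\omega_3$ with $\omega_3\neq0$. Lifts of $1,-a,-b$ have the required property.
\end{proof}

\begin{rem}\label{nine}
If $t\equiv m\bmod p$, which means that $p$ divides the degree of $N_t$, then $\eta$ drops out of Lemma \ref{norm}. This already gives counterexamples. Over $\Q_3$, take $m=7$. Then $G=N_1$ has degree $9$ and is congruent to $\pm1$ modulo $9$ on primitive vectors. By Lemma \ref{pack}, the form
\[
\sum_{i=0}^3 9^i\big(G(x_i)+2G(x_i')+4G(x_i'')\big)+3^8\nu_9(z)
\]
of degree $9$ in $93$ variables is anisotropic.
\end{rem}

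\section{Proof of the main theorem}\label{s3}

In degrees prime to $p$, the term $\eta$ in Lemma \ref{norm} cannot be removed, because it records the effect of scaling $x$ by $1+p\O_K$. We will move it into a different coordinate of an extension $L/K$.

\begin{prop}\label{Phi}
Let $p$ be odd and let $K/\Q_p$ be unramified. Let $R\geq3$ and $T\geq2R-2$, and let $m\geq2$ be prime to $p$. There is a form $\Phi$ over $K$ of degree $Rm+T(q-1)$ in $(3R-2)m$ variables such that $v(\Phi(x))\in\{0,R\}$ for every primitive $x$.
\end{prop}

\begin{proof}
Let $E/K$ and $L/K$ have degrees $m$ and $R$. The field $\F_{q^R}$ has $q^{R-1}$ elements with any prescribed trace to $\F_q$. The number of elements that do not generate it over $\F_q$ is at most $\sum_{1\leq j\leq R/2}q^j<q^{R-1}$. We may therefore choose $w\in\O_L$ whose residue generates $\F_{q^R}$ and such that
\begin{equation}\label{trace}
\Tr_{L/K}(w)\equiv T\bmod p.
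\end{equation}
Put $\xi=w-m$. Then $1,\xi,\dots,\xi^{R-1}$ is a basis of $\O_L$ over $\O_K$.

The variables are $3R-2$ elements of $E$, namely $x_{s,j}$ for $0\leq s\leq R-2$ and $1\leq j\leq3$, and one more element $x_*$. With $N_t$ and $a_j$ as in Lemmas \ref{norm} and \ref{three}, set
\[
F_t=\sum_{s=0}^{R-2}\xi^s\sum_{j=1}^3a_jN_t(x_{s,j})+p\,\xi^{R-1}N_t(x_*).
\]
This is an integral form of degree $m+t(q-1)$ with values in $L$.

We first study the values of these forms. Fix a primitive vector $x$. Write $\omega_{s,j}=\omega(\Nm_{E/K}x_{s,j})$ and $\omega_*=\omega(\Nm_{E/K}x_*)$, and put
\[
\alpha_s=\sum_ja_j\omega_{s,j},\qquad\beta_s=\sum_ja_j\omega_{s,j}\,\eta(x_{s,j}).
\]
All these elements lie in $\O_K$. By Lemma \ref{norm}, for every $t\geq0$ we have
\begin{equation}\label{linear}
F_t(x)\equiv P(t)\bmod p^2,
\end{equation}
where $P\in\O_L[X]$ is the polynomial
\[
P(X)=\sum_{s=0}^{R-2}\xi^s\big(\alpha_s+p(X-m)\beta_s\big)+p\,\xi^{R-1}\omega_*
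\]
of degree at most one. Since $w-m=\xi$, the coordinates of $P(w)$ in the basis $1,\xi,\dots,\xi^{R-1}$ are
\[
\alpha_0,\quad\alpha_1+p\beta_0,\quad\dots,\quad\alpha_{R-2}+p\beta_{R-3},\quad p\omega_*+p\beta_{R-2}.
\]

We claim that they are not all divisible by $p^2$. Suppose that some $x_{s,j}$ is a unit, and take the least such $s$. Then $\beta_{s'}=0$ for $s'<s$. The coordinate of $\xi^s$ is therefore $\alpha_s$, which is non-zero modulo $p^2$ by Lemma \ref{three}. If no $x_{s,j}$ is a unit, then $x_*$ is a unit, and the last coordinate is $p\omega_*\not\equiv0\bmod p^2$. This proves the claim.

Thus $\epsilon=v(P(w))$ is $0$ or $1$. The coefficient of $X$ in $P$ is divisible by $p$, so the polynomial $P_0=p^{-\epsilon}P$ has coefficients in $\O_L$. From \eqref{linear} we obtain
\begin{equation}\label{unit}
p^{-\epsilon}F_t(x)\equiv P_0(t)\bmod p\quad\text{for all }t\geq0,\qquad P_0(w)\in\O_L^\times .
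\end{equation}

Next we build a homogeneous form that computes the norm of $P_0(w)$. Let $\ell_0,\ell_1,\ell_2\in\Z[\frac12][X]$ be the Lagrange interpolation polynomials for the nodes $0,1,2$. For $1\leq i\leq R$ put $w_i=\sigma^i(w)$, and let $F_t^{(i)}$ and $P_0^{(i)}$ be obtained by applying $\sigma^i$ to the coefficients of $F_t$ and $P_0$. Here $F_t$ is regarded as a polynomial over $\O_L$ in the $K$-coordinates of the variables. Define
\[
\Phi_0=\sum_{(t_1,\dots,t_{R-1})\in\{0,1,2\}^{R-1}}\Big(\prod_{i=1}^{R-1}\ell_{t_i}(w_i)\,F^{(i)}_{t_i}\Big)\,F^{(R)}_{T-t_1-\dots-t_{R-1}} .
\]
The last index is non-negative because $T\geq2R-2$, and the coefficients lie in $\O_L$ because $p$ is odd. In each summand the $R$ indices add up to $T$. So $\Phi_0$ is homogeneous of degree $Rm+T(q-1)$.

The polynomial
\[
H(X_1,\dots,X_{R-1})=P_0^{(1)}(X_1)\cdots P_0^{(R-1)}(X_{R-1})\,P_0^{(R)}(T-X_1-\dots-X_{R-1})
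\]
has degree at most two in each variable. It therefore equals its Lagrange interpolation on $\{0,1,2\}^{R-1}$. By \eqref{unit},
\[
p^{-R\epsilon}\Phi_0(x)\equiv H(w_1,\dots,w_{R-1})\bmod p .
\]
By \eqref{trace} we have $T-w_1-\dots-w_{R-1}\equiv w_R\bmod p$. Hence the right hand side is congruent to $\Nm_{L/K}(P_0(w))$, which is a unit of $\O_K$.

Finally, choose $\gamma\in\O_L$ with $\Tr_{L/K}(\gamma)=1$, and put $\Phi=\Tr_{L/K}(\gamma\Phi_0)$. Then
\[
p^{-R\epsilon}\Phi(x)\equiv\Nm_{L/K}(P_0(w))\bmod p,
\]
so $v(\Phi(x))=R\epsilon\in\{0,R\}$.
\end{proof}

\begin{thm}\label{main}
Let $p$ be odd and let $K/\Q_p$ be unramified. Suppose that $R\geq3$, that $\gcd(R,q-1)$ divides $d$, and that $d>(12R+27)(q-1)$. Then there is an anisotropic form of degree $d$ over $K$ in more than $d^2$ variables.
\end{thm}

\begin{proof}
Let $g=\gcd(R,q-1)$. The integers $T$ for which
\[
m=\frac{d-T(q-1)}R
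\]
is an integer form a residue class modulo $R/g$. For consecutive members of this class, the values of $m$ differ by $(q-1)/g$, which is prime to $p$. So we can choose $T$ in this class with $2R-2\leq T\leq4R-3$ and $p\nmid m$.

Since
\[
\frac{(4R-3)(3R-2)}{R-2}=12R+7+\frac{20}{R-2}\leq12R+27,
\]
we have $(3R-2)T(q-1)<(R-2)d$. It follows that
\begin{equation}\label{gain}
(3R-2)m>\frac{(3R-2)d-(R-2)d}{R}=2d.
\end{equation}
In particular $m\geq2$. Proposition \ref{Phi} gives a form $\Phi$ of degree $d$ in more than $2d$ variables. By Lemma \ref{pack}, the form
\[
\Phi(x)+\sum_{0<i<d,\ i\neq R}p^i\nu_d(z_i)
\]
is anisotropic. It has more than $2d+(d-2)d=d^2$ variables.
\end{proof}

\begin{rem}\label{59}
The bound on $d$ was used only to secure \eqref{gain}. Over $\Q_3$ we may take $R=3$, $T=4$ and $m=17$. Then $d=59$ and $(3R-2)m=119$, and we get an anisotropic form of degree $59$ in $59^2+1$ variables.
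\end{rem}

\section{Monodromy and examples over arbitrary $p$-adic fields}\label{s4}

Now let $K$ be any finite extension of $\Q_p$. Let $e$ be its ramification index, and put $k=e+1$. We write $n(d)$ for the supremum of the numbers of variables of anisotropic forms of degree $d$ over $K$.

\begin{thm}\label{all}
There is a $\delta>0$ such that $n(d)\geq d^{2+\delta}$ for all large $d$.
\end{thm}

We again use forms with values in an extension $L$. We first confine the uncontrolled factor in their values to $1+\pi\O_K$. We then choose $L$ so that an analogue of Lemma \ref{three} holds for all such factors at once.

\begin{lem}\label{G}
Let $L/K$ have degree $f$. There is an integer $c\geq0$ with the following property. For every $E/L$ of degree $m\geq k+1$, there is an integral form $G\colon E\to L$ of degree $m+c$ such that, for each $x\in\O_E$,
\[
G(x)\equiv\theta\cdot\omega(\Nm_{E/L}x)\bmod\pi^k\qquad\text{for some }\theta\in1+\pi\O_K .
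\]
\end{lem}

\begin{proof}
Put $s=k+1$ and $S=q^s$. Then $S\geq(q+1)k$, and the $S$-th power of any element of $1+\pi\O_E$ is $1$ modulo $\pi^k$. Put $h=kq^{s+kf}$ and $c=h(q-1)$.

For $i\in\Z/fm$ let $y_i=\sigma^i(x)$ and $u_i=y_{i-1}^q/y_i$, and let $N=\prod_{j\in\Z/m}y_{fj}=\Nm_{E/L}x$. We treat the $y_i$ as indeterminates. For $r\in\Z$, let $\Lambda_r$ be the $\O_E$-span of the Laurent monomials $N\prod_iu_i^{c_i}$ with $\sum_ic_i=r$. Its elements are homogeneous of degree $m+r(q-1)$. It is a module over the ring $\O_E[(u_i/u_0)^{\pm1}]$, generated by any one of these monomials. Let $\mathfrak a$ be the ideal generated by the elements $u_i/u_0-1$. When $x$ is a unit we have $u_i\equiv1\bmod\pi$, so the elements of $\mathfrak a^k\Lambda_r$ vanish at $x$ modulo $\pi^k$.

We claim that every element of $\Lambda_h$ is congruent modulo $\mathfrak a^k\Lambda_h$ to a polynomial in the $y_i$. It suffices to find, for any $0\leq l<k$ and any $i_1,\dots,i_l$, a monomial $M\in\Lambda_h$ such that
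\[
M\,(u_{i_1}/u_0-1)\cdots(u_{i_l}/u_0-1)
\]
is a polynomial. Indeed, these products span $\mathfrak a^l\Lambda_h/\mathfrak a^{l+1}\Lambda_h$ over $\O_E$, however the monomials $M$ are chosen. As $S\geq(q+1)k$, it is enough that $M$ has non-negative exponents and is divisible by $y_i^S$ for each $i$ in the set $J=\{i_1,\dots,i_l,-1\}$.

We obtain $M$ from $N$ by $h$ moves, each replacing a factor $y_i$ by $y_{i-1}^q$. Since $|J|\leq k\leq m$, we can assign to the elements $i\in J$ distinct factors $y_{i+D_i}$ of $N$ with $s\leq D_i<s+kf$. Fewer than $q^{s+kf}$ moves turn such a factor into $y_i^{q^{D_i}}$. Since $m\geq k+1$, some factor of $N$ has not been assigned. We spend the remaining moves on it and on the factors derived from it. This proves the claim.

Choose $\gamma\in\O_E$ with $\Tr_{E/K}(\gamma)=1$, and put $\theta_0=\sum_i\sigma^i(\gamma)u_i$. At a unit $x$, its value $\Tr_{E/K}(\gamma u_0)$ lies in $1+\pi\O_K$. The monomial $N'=\prod_jy_{fj-s}^S$ lies in some $\Lambda_{h'}$, and at a unit $x$ it is congruent to $\omega(N)$ modulo $\pi^k$. Choose $a,b\geq0$ with $a-Sb=h-h'$. Then $N'\theta_0^au_0^{-Sb}$ lies in $\Lambda_h$.

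By the claim there is a polynomial $G_0\in\Lambda_h$ such that $G_0(x)\equiv\theta_0^a\,\omega(N)\bmod\pi^k$ for all units $x$. The right hand side lies in $L$. So we may take $G=\Tr_{E/L}(\gamma'G_0)$, where $\gamma'\in\O_E$ satisfies $\Tr_{E/L}(\gamma')=1$. For non-units the required congruence holds because $m+c\geq k$.
\end{proof}

Let $C(X,Y)$ be the reduction modulo $p$ of $(X^p+Y^p-(X+Y)^p)/p$. The addition law for Witt vectors gives
\begin{equation}\label{witt}
[x]+[y]-[x+y]\equiv p\,[C(x,y)^{1/p}]\bmod p^2 .
\end{equation}

We will use Chebotarev's theorem in the following form \cite[Proposition 6.4.8]{FJ}. Let $\mathcal M/\F_{Q_0}(t)$ be a finite Galois extension with constant field $\F_{Q_0}$, and let $\tau$ be an element of its Galois group. As $Q$ runs over the powers of $Q_0$, the number of $t_0\in\F_Q$ that are unramified in $\mathcal M\F_Q$ with Frobenius conjugate to $\tau$ tends to infinity.

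\begin{lem}\label{mono}
There are a finite extension $\F_Q/\F_q$ and $\alpha,\beta\in\F_Q$ such that none of the binary forms
\[
C(X,Y)+(\alpha+\lambda)X^p+(\beta+\mu)Y^p\qquad(\lambda,\mu\in\F_q)
\]
has a non-trivial zero over $\F_Q$.
\end{lem}

\begin{proof}
Fix $\beta\in\F_{q^2}\setminus\F_q$, and consider the polynomials
\[
P_{\lambda,\mu}(X)=(t^{1-p}+\lambda)X^p+C(X,1)+\beta+\mu
\]
over $\F_{q^2}(t)$. We first find an element of the local monodromy group at $t=0$ that fixes no root of any of them.

Let $\Omega=\overline{\F}_p((t))$. The Newton polygon shows that every root has $t$-adic valuation $(p-1)/p$. Since $C(X,1)\equiv-X\bmod X^2$, the derivative at a root is a unit, so the polynomials are separable. Choose $Z_\mu$ with
\[
Z_\mu^p-Z_\mu=-(\beta+\mu)/t.
\]
No element $z/t$ with $z\in\overline\F_p^{\times}$ has the form $W^p-W$ with $W\in\Omega$. There is also an $\F_p$-linear form on $\F_q+\F_p\beta$ that vanishes on $\F_q$ and sends $\beta$ to $1$. By Artin--Schreier theory, some $\tau\in\Gal(\Omega^{\rm sep}/\Omega)$ therefore satisfies $\tau(Z_\mu)=Z_\mu+1$ for every $\mu$.

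Let $\rho$ be a root of $P_{\lambda,\mu}$, and put $W=\rho/t-Z_\mu$. Dividing the equation for $\rho$ by $t$ gives
\[
W^p-W=-\big(\lambda\rho^p+C(\rho,1)+\rho\big)/t .
\]
The right hand side is integral, because $p-1\geq1$ and $2(p-1)/p\geq1$. The complete field $\Omega(\rho)$ has algebraically closed residue field, so Hensel's lemma gives $W\in\Omega(\rho)$. Thus $Z_\mu\in\Omega(\rho)$, and $\tau$ does not fix $\rho$.

Now let $\mathcal M$ be the splitting field of all the $P_{\lambda,\mu}$ over $\F_{q^2}(t)$, embedded in $\Omega^{\rm sep}$, and let $\F_{Q_0}$ be its constant field. Then $\tau$ restricts to an element of $\Gal(\mathcal M/\F_{Q_0}(t))$. By Chebotarev's theorem, for a large power $Q$ of $Q_0$ there is a point $t_0\in\F_Q^\times$ with Frobenius conjugate to $\tau$, at which the leading coefficients and the discriminants of the $P_{\lambda,\mu}$ do not vanish. The specialized polynomials have degree $p$ and no root in $\F_Q$. We take $\alpha=t_0^{1-p}$.
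\end{proof}

\begin{lem}\label{many}
Let $L/K$ have residue field $\F_Q$ as in Lemma \ref{mono}. There are $a_0,\dots,a_k\in\O_L$ such that
\[
\sum_{j=0}^ka_j\theta_j[x_j]\not\equiv0\bmod\pi^k
\]
for all $\theta_j\in1+\pi\O_K$ and all non-zero $(x_0,\dots,x_k)\in\F_Q^{k+1}$.
\end{lem}

\begin{proof}
Take
\[
a_0=1+p[\alpha^{1/p}],\quad a_1=1+p[\beta^{1/p}],\quad a_2=-1,\quad a_{j+2}=\pi^j\quad(1\leq j\leq e-1),
\]
and suppose that the sum vanishes modulo $\pi^k$. Reduction modulo $\pi$ gives $x_2=x_0+x_1$.

The module $V=\pi\O_L/\pi^{e+1}\O_L$ is killed by $p$. It is therefore an $\F_Q$-vector space, equal to $(\pi\O_K/\pi^{e+1}\O_K)\otimes_{\F_q}\F_Q$. By \eqref{witt}, our relation becomes the equality
\begin{multline*}
\big(C(x_0,x_1)^{1/p}+\alpha^{1/p}x_0+\beta^{1/p}x_1\big)\,p\\
+x_0(\theta_0-\theta_2)+x_1(\theta_1-\theta_2)+\sum_{j=1}^{e-1}x_{j+2}\,\theta_{j+2}\pi^j=0
\end{multline*}
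in $V$. The elements $\theta_{j+2}\pi^j$ for $1\leq j\leq e-1$, together with $p$, form a basis of $V$ defined over $\F_q$. In this basis, $\theta_0-\theta_2$ and $\theta_1-\theta_2$ have coordinates in $\F_q$. Taking the coefficient of $p$ and raising it to the $p$-th power, we find
\[
C(x_0,x_1)+(\alpha+\lambda)x_0^p+(\beta+\mu)x_1^p=0
\]
for some $\lambda,\mu\in\F_q$. By Lemma \ref{mono} we get $x_0=x_1=0$, and so $x_2=0$. The other coefficients then show that the remaining $x_j$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Let $L$ and $a_j$ be as in Lemma \ref{many}, and put $f=[L:K]$. For $m\geq k+1$, let $G$ be the form of degree $d_1=m+c$ given by Lemma \ref{G}. On primitive vectors, $\sum_{j=0}^ka_jG(x_j)$ has valuation in $\{0,\dots,k-1\}$. By Lemma \ref{pack},
\[
\sum_{0\leq i<\lfloor d_1/k\rfloor}\pi^{ki}\sum_{j=0}^ka_jG(x_{i,j})
\]
is an anisotropic system of $f$ forms of degree $d_1$. It has $n_1=(k+1)\lfloor d_1/k\rfloor f(d_1-c)$ variables, and $n_1>fd_1^2$ for all large $d_1$.

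Take the form \eqref{standard} of degree $r$ in $r^2$ variables. Substitute into it $\lfloor r^2/f\rfloor$ copies of this system in disjoint variables, and set its remaining variables equal to zero. This gives
\[
n(rd_1)\geq\lfloor r^2/f\rfloor n_1>(rd_1)^2
\]
when $r$ is large in terms of $d_1$. Choosing $d_1$ and $r$ to be prime, we find coprime integers $A,B>1$ and a $\delta>0$ such that $n(A)\geq A^{2+2\delta}$ and $n(B)\geq B^{2+2\delta}$.

Composing anisotropic forms, and multiplying anisotropic forms in the same variables, gives
\[
n(dd')\geq n(d)\,n(d'),\qquad n(d+d')\geq\min\{n(d),n(d')\}.
\]
In particular, $n(g)\geq g^{2+2\delta}$ whenever $g=A^iB^j$.

Let $d$ be large, put $M=d/(\log d)^2$, and let $I$ be the least integer with $A^I\geq M$. For $0\leq i\leq I$, let $g_i$ be the least number of the form $A^iB^j$ with $j\geq0$ that is at least $M$. Then $g_I=A^I$, and $g_i<BM$ for $i<I$. Since $B$ is a unit modulo $A$, we can successively choose $c_0,\dots,c_{I-1}\in\{0,\dots,A-1\}$ with
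\[
d\equiv\sum_{i<I}c_ig_i\bmod A^I .
\]
The sum is at most $IABM$, which is less than $d$ because $I=O(\log d)$. So $d$ is a sum of numbers $g_i$, with repetitions allowed. Therefore $n(d)\geq M^{2+2\delta}\geq d^{2+\delta}$.
\end{proof}

\section{Exceptional primes in the Ax--Kochen theorem}\label{s5}

\begin{cor}\label{exc}
The sets $\A(d)$ have the following properties.
\begin{enumerate}
\item For all large $d$, every prime $p\leq d/(13\log d)$ lies in $\A(d)$.
\item An odd prime $p\leq d/63$ lies in $\A(d)$ if $p\not\equiv1\bmod3$ or if $3\mid d$.
\item As $d\to\infty$, we have $|\A(d)|\geq(\frac1{126}-o(1))\,d/\log d$ and $\max\A(d)\geq(\frac1{63}-o(1))\,d$.
\end{enumerate}
\end{cor}

\begin{proof}
The prime $2$ lies in $\A(d)$ for all large $d$ by Theorem \ref{all}. Let $p\leq d/(13\log d)$ be odd, and let $R$ be the least odd prime not dividing $p-1$. The product of the odd primes below $R$ divides $p-1$, so it is less than $d$. The prime number theorem gives $R\leq(1+o(1))\log d$, uniformly in $p$. Thus $(12R+27)(p-1)<d$ for large $d$, and Theorem \ref{main} proves (1).

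Statement (2) is Theorem \ref{main} with $R=3$. Statement (3) follows from (2) and the prime number theorem for the class of $2$ modulo $3$.
\end{proof}

\end{document}
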